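\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\begin{document}

\title{On level repulsion for point scatterers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A point scatterer is a rank one perturbation of the Laplacian. Since the work of \v{S}eba in 1990, it has been expected to make the energy levels of an integrable system repel each other. The known derivations of this effect assume that the unperturbed levels form a Poisson process. Does it occur for an actual operator? We prove that it does for almost every three dimensional flat torus with quasi-periodic boundary conditions, at every coupling. The proportion of normalized spacings below $s$ behaves as $\frac{\pi\sqrt3}{4}s^2$ for small $s$, as predicted by Bogomolny, Gerland and Schmit. On the way we prove that the unperturbed levels have Poisson correlations of orders two, three and four.
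\end{abstract}

\maketitle

\section{Introduction}

A free quantum particle on a three dimensional flat torus is described by the operator
$$
H=(-i\nabla+\alpha)^\top A\,(-i\nabla+\alpha)\quad\text{in } L^2(\R^3/2\pi\Z^3).
$$
The positive definite matrix $A$ determines the metric. The vector $\alpha\in[0,1]^3$ is the quasi-momentum, or the Aharonov--Bohm flux. The eigenfunctions are the plane waves $e^{im\cdot x}$, and the eigenvalues $\lambda_1\le\lambda_2\le\dots$ are the numbers
\begin{equation}\label{base}
(m+\alpha)^\top A\,(m+\alpha),\qquad m\in\Z^3 .
\end{equation}
For almost all $(A,\alpha)$ they are positive and distinct, which we assume from now on.

A \emph{point scatterer} is a self-adjoint extension, other than $H$ itself, of the restriction of $H$ to the functions which vanish at a given point. These extensions form a family $H_\gamma$, $\gamma\in\R$, and the eigenvalues of $H_\gamma$ are the roots of the equation
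\begin{equation}\label{sec}
\sum_{k=1}^\infty\Big(\frac1{\lambda_k-\widetilde\lambda}-\frac{\lambda_k}{\lambda_k^2+1}\Big)=\gamma,
\end{equation}
see \cite{CdV}, \cite{AGHH}. Each interval $(\lambda_n,\lambda_{n+1})$ contains exactly one root $\widetilde\lambda_n$, and one more root lies below $\lambda_1$. The normalized levels
\begin{equation}\label{unf}
x_n=c_A\lambda_n^{3/2},\qquad \widetilde x_n=c_A\widetilde\lambda_n^{3/2},\qquad c_A=\frac{4\pi}{3\sqrt{\det A}},
\end{equation}
satisfy Weyl's law $x_n\sim\widetilde x_n\sim n$.

According to the conjecture of Berry and Tabor \cite{BT}, the levels of a generic integrable system look locally like a Poisson process. In particular, spacings below a small number $s$ should occur with frequency about $s$. \v{S}eba \cite{Se} observed, for a rectangular billiard, that a point scatterer makes small spacings much rarer, although it does not affect the classical motion; see also \cite{AS} and, for dimension three, \cite{SC}. Bogomolny, Gerland and Schmit \cite{BGS} replaced the unperturbed levels by independent random points. For equal residues, as in \eqref{sec}, they found that the density of small spacings is
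\begin{equation}\label{pred}
\tfrac{\pi\sqrt3}{2}\,s\,(1+o(1)),\qquad s\to0 ;
\end{equation}
see also \cite{BGiS}, \cite{BBK}. Such vanishing of the density is called linear level repulsion.

The rigorous theory, surveyed in \cite{U}, shows that the dimension matters. Rudnick and Uebersch\"ar \cite{RU} proved that on a two dimensional torus a fixed scatterer does not change the spacing distribution. To see repulsion there, one has to let the coupling vary with the energy. In dimension three they showed that the levels move, on average, by half of the mean spacing, which does not tell how often two of them come close. Above dimension three there are no point scatterers. We are left with the following problem.

\begin{equation}\label{Q}\tag{Q}
\text{\begin{minipage}{0.8\textwidth}\em
Does a fixed point scatterer on a generic three dimensional torus produce level repulsion, and is the law \eqref{pred} correct?
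\end{minipage}}
\end{equation}
\medskip

We approach it as Chigansky, Kleptsyna and Marushkevych \cite{CKM} approach the eigenproblem for a Gaussian process pinned at one point. Pinning is also a rank one perturbation. It leads to an equation like \eqref{sec}, whose residues are the squared values of the base eigenfunctions at that point. For the fractional Brownian motion they show that these residues are eventually equal. They then compare the equation with a solvable model, and transfer the roots from the model by means of a lower bound on the derivative.

On the torus the residues are equal because plane waves have constant modulus. The poles, however, are irregular, and the model of \cite{CKM}, built on an arithmetic progression, has to be replaced. We will see that almost every small spacing is governed by an equation with just three poles. The remaining poles can be controlled by the correlations of $(x_n)$ of order four. Thus the full Berry--Tabor conjecture is not needed to answer \eqref{Q}, and we prove the part of it which is needed.

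\section{The main result}

The sequence $(x_n)$ has \emph{Poisson correlations of order $k$} if
\begin{equation}\label{cor}
\lim_{X\to\infty}\frac1X\sum^*_{x_{n_0}\le X}f\big(x_{n_1}-x_{n_0},\dots,x_{n_{k-1}}-x_{n_0}\big)=\int_{\R^{k-1}}f
\end{equation}
for all $f\in C_c(\R^{k-1})$. The star means that the indices $n_0,\dots,n_{k-1}$ are distinct. By approximation, \eqref{cor} then holds for all Riemann integrable $f$ with compact support. An equivalent definition is obtained by summing over $X<x_{n_0}\le 2X$.

For flat tori, much is known when $k=2$. Sarnak \cite{Sa} treated almost all two dimensional tori, and Eskin, Margulis and Mozes \cite{EMM} found explicit Diophantine conditions. Marklof \cite{M1,M2} treated cubic tori with Diophantine flux, and Kim, Marklof and Welsh \cite{KMW} treated almost all rectangular three dimensional tori. For $k\ge3$, VanderKam \cite{V} proved \eqref{cor} for almost all tori of dimension large compared with $k$. In dimension two, Aistleitner, Blomer and Radziwi\l\l\ \cite{ABR} obtained the case $k=3$ on average over the tori. To the best of our knowledge, neither the case $k\ge 3$ for individual tori of dimension at most three, nor level repulsion for a point scatterer on such a torus, has been established before.

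Let
$$
P_N(s)=\frac1N\,\#\big\{2\le n\le N:\ \widetilde x_n-\widetilde x_{n-1}\le s\big\}.
$$

\begin{thm}\label{main}
For Lebesgue almost every pair $(A,\alpha)$ the following holds.

\medskip\noindent
{\bf 1.} The levels $(x_n)$ of $H$ have Poisson correlations of orders $2$, $3$ and $4$.

\medskip\noindent
{\bf 2.} For every $\gamma\in\R$, both $\liminf_{N\to\infty}P_N(s)$ and $\limsup_{N\to\infty}P_N(s)$ are equal to
\begin{equation}\label{law}
\frac{\pi\sqrt3}{4}\,s^2+O\big(s^{9/4}\log^3(1/s)\big),\qquad s\to0 .
\end{equation}
\end{thm}

\begin{rem}\

\medskip\noindent
{\bf a.} By assertion 1 and inclusion--exclusion, the corresponding limits for the unperturbed levels lie between $s-s^2/2$ and $s$. Hence every point scatterer, whatever its coupling, changes the exponent from $1$ to $2$. The main term in \eqref{law} is the integral of \eqref{pred}.

\medskip\noindent
{\bf b.} The theorem describes the behaviour at zero of every limit point of $P_N$. It does not assert that $P_N$ converges. The proof averages over both $A$ and $\alpha$, so it gives no explicit pair $(A,\alpha)$ and does not cover $\alpha=0$. Nor does it cover the two dimensional model with energy dependent coupling.

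\medskip\noindent
{\bf c.} The same law holds for a Gaussian bridge. Take the complex Gaussian field with covariance operator $H^{-\beta}$, $\beta>3/2$, and condition it to vanish at a point. As in \cite{CKM}, the nonzero eigenvalues $\widetilde\lambda^{-\beta}$ of the new covariance operator solve
$$
\sum_{k}\frac 1{x_k^{\kappa}-\widetilde x^{\kappa}}=0,\qquad \kappa=2\beta/3>1,
$$
in the variables \eqref{unf}. Multiplying by $\kappa\widetilde x^{\kappa-1}$ and arguing as in Lemma \ref{red} gives \eqref{trunc}. Apart from interlacing, this is the only property of the roots that we use.
\end{rem}

\section{Proof of Theorem \ref{main}}

\subsection{A preview}

Let us first recall the heuristic origin of the constant in \eqref{law}, cf.\ \cite{BGS}. Suppose that three consecutive levels are separated by small gaps $a$ and $b$, and discard all the other terms in \eqref{sec}. With the middle level at the origin, the equation becomes
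\begin{equation}\label{model}
\frac1{-a-x}+\frac1{-x}+\frac1{b-x}=0,
\end{equation}
that is, $3x^2+2(a-b)x-ab=0$. The distance between its roots is
$$
D(a,b)=\tfrac23\sqrt{a^2+ab+b^2}.
$$
The positive quadrant cuts out one sixth of the ellipse $\{D\le s\}$, and therefore
\begin{equation}\label{area}
\vol\{a,b>0:\ D(a,b)\le s\}=\tfrac{\pi\sqrt3}{4}s^2 .
\end{equation}
Two things are needed to turn this calculation into a proof.

\begin{enumerate}
\item Close triples and quadruples of levels must have the Poisson frequencies. Following Sarnak \cite{Sa} and VanderKam \cite{V}, we estimate a second moment over the parameters. It involves eight lattice points, and the difficulty lies in their degenerate configurations. We localize before squaring, so that the second quadruple is a small deformation of the first. In barycentric coordinates, all the degeneracies are then described by one explicit $6\times3$ matrix.

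\item The discarded terms must be negligible outside a set of levels of density $o(s^2)$. Their sum is essentially a discrete Hilbert transform of the level counts, and a fourth moment bound for these counts turns out to be enough.
\end{enumerate}

Below, $a\lesssim b$ means $a\le Cb$, where $C$ does not depend on the asymptotic parameters $R$, $X$, $\delta$, $L$ and $s$. We write $e(z)=e^{2\pi iz}$.

\subsection{The unperturbed levels}

We begin with the matrix just mentioned. Let
$$
\T=\{t=(t_0,\dots,t_3)\in\R^4:\ t_0+\dots+t_3=0\}.
$$
For $u=(u_{ij})_{0\le i\ne j\le 3}\in\R^{12}$, let $B$ be the $4\times4$ matrix with off-diagonal entries $u_{ij}$ and all row sums equal to $1$. Define the linear map $M_u:\T\to\R^6$ by
\begin{equation}\label{M}
(M_ut)_{ij}=\sum_{l=0}^3t_lB_{li}B_{lj},\qquad 0\le i<j\le3 .
\end{equation}
This is a quadratic polynomial in $u$ without constant term, and its linear part is
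\begin{equation}\label{lin}
(L_ut)_{ij}=t_iu_{ij}+t_ju_{ji}.
\end{equation}
Let $\sigma_1(u)\le\sigma_2(u)\le\sigma_3(u)$ be the singular values of $M_u$.

\begin{lem}\label{sub}
There is a cube $Q\subset\R^{12}$, centered at the origin, such that for $0<\delta\le1$ the sets $\{u\in Q:\sigma_j(u)\le\delta\}$, $j=1,2,3$, have volumes $O(\delta^4)$, $O(\delta^7)$ and $O(\delta^{12})$ respectively.
\end{lem}

\begin{proof}
We may assume that $\delta$ is small. We will use a simple observation. Let a linear map $\ell$ satisfy $|\ell\xi|\ge c|\xi|$ on a subspace $V$, and let $\Psi$ be a smooth map on a convex set with $\|D\Psi-\ell\|\le c/2$. Then $|\Psi(u)-\Psi(u')|\ge\frac c2|u-u'|$ whenever $u-u'\in V$. Hence each translate of $V$ meets $\{|\Psi|\le\delta\}$ in a set of diameter at most $4\delta/c$.

\medskip\noindent
1) \emph{The bound for $\sigma_3$.} Taking $t=e_i-e_k$ with $k\notin\{i,j\}$ in \eqref{lin} recovers $u_{ij}$. Thus $u\mapsto L_u$ is injective, and $\sigma_3(u)=\|M_u\|\gtrsim|u|$ if $Q$ is small enough.

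\medskip\noindent
2) \emph{The bound for $\sigma_2$.} Let $\Pi\subset\T$ be a two dimensional subspace and regard $t_0,\dots,t_3$ as linear functionals on $\Pi$. They span the dual space and their sum is zero. By \eqref{lin}, the rank of $u\mapsto L_u|_\Pi$ equals
$$
\sum_{i<j}\dim\operatorname{span}(t_i,t_j).
$$
At most one of the functionals vanishes. If one does, the other three are pairwise independent and the rank is $9$. If none does, no three of them are proportional, so at least four pairs are independent and the rank is at least $10$. By compactness, the ninth largest singular value of $u\mapsto L_u|_\Pi$ is bounded below uniformly in $\Pi$. For small $Q$, the observation and Fubini's theorem give
$$
\vol\{u\in Q:\ \|M_u|_\Pi\|\lesssim\delta\}\lesssim\delta^9 .
$$
If $\sigma_2(u)\le\delta$, then $\|M_u|_\Pi\|\lesssim\delta$ for some $\Pi$ from a fixed $\delta$-net of $O(\delta^{-2})$ planes. This gives $O(\delta^7)$.

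\medskip\noindent
3) \emph{The bound for $\sigma_1$.} Fix a unit vector $t\in\T$ outside the finite set $F=\{(e_i-e_j)/\sqrt2:\ i\ne j\}$. Relabel the indices so that $|t_0|\ge|t_1|\ge|t_2|\ge|t_3|$. Then $|t_1|\ge1/6$ and $|t_2|\gtrsim\dist(t,F)$.

Freeze the variables $u_{ij}$ with $i>j$ and put $z_{ij}=t_iu_{ij}$ for $i<j$. A variable from row $l$ of $B$ enters \eqref{M} only through the term with the factor $t_l$. Hence the Jacobian matrix of $z\mapsto M_ut$ is $I+O(|u|)$, uniformly in $t$. By the observation, the condition $|M_ut|\lesssim\delta$ confines $z$ to a set of volume $O(\delta^6)$. Returning to $u$, we get
$$
\vol\{u\in Q:\ |M_ut|\lesssim\delta\}\lesssim\frac{\delta^6}{|t_0|^3|t_1|^2|t_2|}\lesssim\frac{\delta^6}{\dist(t,F)} .
$$
Take a maximal $\delta$-separated set of unit vectors in $\T$ at distance at least $\delta$ from $F$. If $\sigma_1(u)\le\delta$, then $|M_ut|\lesssim\delta$ for one of them. The unit sphere of $\T$ is two dimensional, so the sum of $1/\dist(t,F)$ over this set is $O(\delta^{-2})$. This gives $O(\delta^4)$.
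\end{proof}

\begin{lem}\label{count}
Let $R$ be large and let $\mathcal U\subset\frac12Q$ be a set whose points are at mutual distances $\gtrsim1/R$. Then the sets
$$
K_u=\{t\in\T:\ R^{1/3}\le|t|\le R^3,\ |M_ut|\le1\}
$$
satisfy $\sum_{u\in\mathcal U}\vol K_u\lesssim R^{12-1/40}$.
\end{lem}

\begin{proof}
The set $K_u$ is empty unless $\sigma_1\le R^{-1/3}$, and
$$
\vol K_u\lesssim\prod_{j=1}^3\min(R^3,1/\sigma_j).
$$
Divide the points with $\sigma_1\le R^{-1/3}$ into $O(\log^3R)$ groups according to the dyadic sizes $\delta_j$ of $\max(\sigma_j,1/R)$. Singular values are Lipschitz functions of $u$. Surround the points of a group by disjoint balls of radius comparable to $1/R$. By Lemma \ref{sub}, the group has $O(R^{12}V)$ elements, where
$$
V=\min(\delta_1^4,\delta_2^7,\delta_3^{12})\lesssim R^{-4/3}.
$$
For a point of this group,
$$
\vol K_u\lesssim
\begin{cases}
\delta_1^{-3}\delta_2^{-1}\delta_3^{-1}\le V^{-41/42}, & \text{if } 1/R<\sigma_2,\\
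\delta_2^{-6}\delta_3^{-1}\le V^{-79/84}, & \text{if } \sigma_2\le1/R<\sigma_3,\\
\delta_3^{-9}\le V^{-3/4}, & \text{if } \sigma_3\le 1/R .
\end{cases}
$$
Each group therefore contributes $O(R^{12}V^{1/42})=O(R^{12-2/63})$, and $2/63>1/40$.
\end{proof}

We now turn to quadruples of eigenvalues of size $R^2$. Let $p(y)=y^\top Ay$ and $\Omega=(\R^3\setminus\{0\})^4$. For $\y=(y_0,\dots,y_3)\in\Omega$ put
$$
v(\y)=\big(p(y_i)-p(y_0)\big)_{i=1}^3,\qquad d(\y)=\det(y_1-y_0,\,y_2-y_0,\,y_3-y_0).
$$
Fix real functions $\chi\in C_c^\infty(\Omega)$ and $f\in C_c^\infty(\R^3)$, and define
\begin{equation}\label{Z}
Z_R=R^{-3}\sum^*_{m_0,\dots,m_3\in\Z^3}\chi(\y)f\big(R^3v(\y)\big),\qquad y_i=\frac{m_i+\alpha}R .
\end{equation}
To describe its limit, disintegrate the Lebesgue measure on $\R^3$ as $\int_0^\infty\mu_E\,dE$, where $\mu_E$ is the surface measure of the ellipsoid $\{p=E\}$ divided by $|\nabla p|$. Its total mass is $\varrho(E)=\frac32c_A\sqrt E$. Let
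$$
\mu=\int_0^\infty\mu_E^{\otimes4}\,dE .
$$
The map $v$ is a submersion on $\Omega$. Hence the image of $\chi\,d\y$ under $v$ has a smooth compactly supported density, whose value at the origin is $\int\chi\,d\mu$.

Fix a smooth weight $\omega\ge0$ with compact support in the cone of positive definite matrices. Let $\E$ denote integration against $\omega(A)\,dA\,d\alpha$. Combining the sum over $m_0$ with the integral over $\alpha$ gives, for any bounded measurable $\Psi$ with compact support,
\begin{equation}\label{shift}
\int_{[0,1]^3}\sum_{m_0,\dots,m_r}\Psi(y_0,\dots,y_r)\,d\alpha
=R^3\sum_{w_1,\dots,w_r\in R^{-1}\Z^3}\int_{\R^3}\Psi(a,a+w_1,\dots,a+w_r)\,da .
\end{equation}
We always put $w_0=0$.

Let $\eps=10^{-4}$ and $\Delta=R^{-\eps}$. Choose a smooth function $\theta:\R\to[0,1]$ which vanishes on $[-1,1]$ and equals $1$ outside $[-2,2]$. Set $\chi_R=\chi\cdot\theta(d/\Delta)$ and write $Z_R=Z_R'+Z_R''$, where $Z_R'$ and $Z_R''$ are the sums \eqref{Z} with the weights $\chi-\chi_R$ and $\chi_R$. The first sum counts nearly coplanar quadruples.

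\begin{lem}\label{flat}
$\E|Z_R'|\lesssim R^{-\eps/4}$.
\end{lem}

\begin{proof}
Apply \eqref{shift} and substitute $b=2Aa$, so that
$$
P(w):=p(a+w)-p(a)=w^\top Aw+b\cdot w .
$$
We obtain $\E|Z_R'|\lesssim\sum_w\vol G_w$. The sum runs over distinct nonzero $w_1,w_2,w_3\in R^{-1}\Z^3$ with $|w_i|\lesssim1$ and $|\det(w_1,w_2,w_3)|\le2\Delta$, and
$$
G_w=\big\{(A,b):\ A\in\operatorname{supp}\omega,\ |b|\lesssim1,\ |P(w_i)|\lesssim R^{-3}\text{ for }i=1,2,3\big\}.
$$

Suppose that $G_w$ is not empty, and take $P$ corresponding to one of its points. Let $\tau w_1$ be the orthogonal projection of $w_3$ on the line $\R w_1$, and let $h=|w_3-\tau w_1|$. Then $|P(\tau w_1)|\lesssim h+R^{-3}$, while
$$
P(\tau w_1)=\tau(\tau-1)\,w_1^\top Aw_1+\tau P(w_1).
$$
Since $A$ is uniformly positive definite, it follows that
$$
|w_3|\,|w_3-w_1|\lesssim|\tau(\tau-1)|\,|w_1|^2+h\lesssim h+R^{-3}\big(1+|w_3|/|w_1|\big).
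$$
Distinct lattice points are at least $1/R$ apart, so the last term is at most $2R^{-1}|w_3||w_3-w_1|$. Thus $h\gtrsim|w_3||w_3-w_1|$ for large $R$.

Using affine functions with unit gradients, we construct three polynomials of degree at most two, which have bounded coefficients and vanish at the origin:
\begin{itemize}
\item $P_1$ is linear and $P_1(w_1)=|w_1|$;
\item $P_2$ is a product of two factors, vanishing at $0$ and at $w_1$ respectively, and $P_2(w_2)=|w_2||w_2-w_1|$;
\item $P_3$ is a product of two factors, vanishing on $\R w_1$ and at $w_2$ respectively, and $P_3(w_3)=h|w_3-w_2|$.
\end{itemize}
The matrix $(P_j(w_i))$ is triangular, and its determinant is $\gtrsim1/W$, where
$$
W=\prod_{0\le i<j\le3}|w_i-w_j|^{-1}.
$$
The product of the three singular values of the linear map $(A,b)\mapsto(P(w_i))_{i=1}^3$ is therefore $\gtrsim1/W$. Hence $\vol G_w\lesssim R^{-9}W$.

Write $W=W_1W_2$, where $W_1$ contains the pairs $01,12,23$ and $W_2$ the pairs $20,03,31$. Each list forms a path, so the sum over all distinct nonzero $w_i$ with $|w_i|\lesssim 1$ satisfies
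$$
R^{-9}\sum W^{4/3}\le R^{-9}\sum\big(W_1^{8/3}+W_2^{8/3}\big)\lesssim\Big(R^{-3}\sum_{w\in R^{-1}\Z^3,\ 0<|w|\lesssim1}|w|^{-8/3}\Big)^3\lesssim1 .
$$
The bounded real triples with $|\det|\lesssim\Delta$ have volume $O(\Delta)$, since $|w_1\times w_2|^{-1}$ is locally integrable. As $\Delta\ge1/R$, there are $O(R^9\Delta)$ such lattice triples. H\"older's inequality gives $\E|Z_R'|\lesssim\Delta^{1/4}$.
\end{proof}

\begin{lem}\label{var}
There is a decomposition $Z_R''=Z_R^{0}+Z_R^{1}$ such that $Z_R^0\to\int\chi\,d\mu\int f$ as $R\to\infty$ for every $(A,\alpha)$, and $\E|Z_R^1|\lesssim R^{-\eps}$.
\end{lem}

\begin{proof}
Identify $(t_1,t_2,t_3)\in\R^3$ with a point of $\T$ by putting $t_0=-t_1-t_2-t_3$, so that $t\cdot v(\y)=\sum_{i=0}^3t_ip(y_i)$. On the support of $\chi_R$ the four points are automatically distinct. By Fourier inversion,
$$
Z_R''=\int_{\R^3}\widehat f(t/R^3)S(t)\,dt,\qquad S(t)=R^{-12}\sum_{m_0,\dots,m_3}\chi_R(\y)\,e\big(t\cdot v(\y)\big).
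$$
Let $Z_R^0$ be the integral over $|t|\le R^{1/2}$, and $Z_R^1$ the rest.

\medskip\noindent
1) \emph{Low frequencies.} For $|t|\le R^{1/2}$, the derivatives of order $k$ of $\chi_R\,e(t\cdot v)$ are $O(R^{k/2})$. Poisson summation gives
$$
S(t)=I(t)+O(R^{-10}),\qquad I(t)=\int\chi_R(\y)\,e\big(t\cdot v(\y)\big)\,d\y .
$$
On the support of $\chi$ we have $|\nabla(t\cdot v)|\gtrsim|t|$, so integration by parts yields $|I(t)|\lesssim_k(1+\Delta|t|)^{-k}$ for all $t$ and $k$. Moreover, $\widehat f(t/R^3)=\int f+O(R^{-5/2})$ for $|t|\le R^{1/2}$. Hence
$$
Z_R^0=\int f\int_{\R^3}I(t)\,dt+o(1)=\int f\int\chi_R\,d\mu+o(1).
$$
Coplanar quadruples on an ellipsoid form a null set, and therefore $\int\chi_R\,d\mu\to\int\chi\,d\mu$.

\medskip\noindent
2) \emph{High frequencies.} Since $S$ is bounded and $\widehat f$ decays rapidly, the range $|t|>R^{3+\eps}$ contributes $O(R^{-10})$. Use a partition of unity to split $\chi_R$ into $O(\Delta^{-24})$ pieces $\psi$, each supported in a cube of side $\Delta^2$, with derivatives of order $k$ of size $O(\Delta^{-2k})$. Let $Z_\psi$ be the contribution of one piece in the range $R^{1/2}<|t|\le R^{3+\eps}$.

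Expand the square and apply \eqref{shift} to the eight points. This gives
\begin{equation}\label{sq}
\E|Z_\psi|^2\lesssim R^{-21}\sum_{w_1,w_2,w_3}\ \sum_{w_0',\dots,w_3'}\iint|J|\,dt\,dt',
\end{equation}
where $t$ and $t'$ are in the above range and
$$
J=\iint\omega(A)\,\psi\big((a+w_i)_i\big)\,\psi\big((a+w_i')_i\big)\,e\big(\operatorname{tr}(A\Xi)+2\xi^\top Aa\big)\,dA\,da,
$$
$$
\xi=\sum_{i=0}^3\big(t_iw_i-t_i'w_i'\big),\qquad \Xi=\sum_{i=0}^3\big(t_iw_iw_i^\top-t_i'w_i'(w_i')^\top\big).
$$
The phase has no quadratic term in $a$, because $t,t'\in\T$. The integral $J$ vanishes unless
\begin{equation}\label{supp}
|w_i|\lesssim1,\qquad|w_i'-w_i|\lesssim\Delta^2,\qquad|\det(w_1,w_2,w_3)|\ge\Delta .
\end{equation}

If $|\xi|>R^{3\eps}$, integration by parts in $a$ shows that $J=O(R^{-k})$ for every $k$. If $|\xi|\le R^{3\eps}$ and $|\Xi|>R^{4\eps}$, integration by parts in $A$ gives the same conclusion. These terms are negligible in \eqref{sq}. In the remaining terms we use $|J|\lesssim1$. For them, every polynomial $P$ of degree at most two, with coefficients bounded by $\|P\|$, satisfies
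\begin{equation}\label{rel}
\Big|\sum_{i=0}^3t_iP(w_i)-\sum_{i=0}^3t_i'P(w_i')\Big|\lesssim R^{4\eps}\|P\| .
\end{equation}

Fix $w_1,w_2,w_3$, which can be done in $O(R^9)$ ways. Let $\beta_0,\dots,\beta_3$ be the barycentric coordinates of the simplex $w_0,\dots,w_3$, that is, the affine functions with $\beta_j(w_i)=\delta_{ij}$. By \eqref{supp}, $\|\beta_j\|\lesssim R^\eps$. The matrix $B_{ij}=\beta_j(w_i')$ has unit row sums, and its off-diagonal part $u$ is $O(\Delta)$. So $u\in\frac12Q$ for large $R$. Since $w_i'=\sum_jB_{ij}w_j$, different quadruples $w'$ give points $u$ at mutual distances $\gtrsim1/R$.

Now take $P=\beta_j$, and then $P=\beta_j\beta_k$ with $j\ne k$, in \eqref{rel}. The latter polynomials vanish at all the $w_i$. We get
$$
t_j=\sum_it_i'B_{ij}+O(R^{5\eps}),\qquad|M_ut'|\lesssim R^{6\eps}.
$$
For large $R$ the second relation implies $t'\in R^{7\eps}K_u$. For a given $t'$, the first confines $t$ to a set of volume $O(R^{15\eps})$. By \eqref{sq} and Lemma \ref{count},
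$$
\E|Z_\psi|^2\lesssim R^{-21}\cdot R^9\cdot R^{15\eps+21\eps}\cdot R^{12-1/40}=R^{36\eps-1/40}.
$$
Summing over the $O(R^{24\eps})$ pieces gives $\E|Z_R^1|\lesssim R^{42\eps-1/80}\le R^{-\eps}$.
\end{proof}

\begin{lem}\label{four}
For almost every $(A,\alpha)$, the sequence $(x_n)$ has Poisson correlations of order $4$.
\end{lem}

\begin{proof}
Write $Z_R=\int\chi\otimes f\,d\zeta_R$, where $\zeta_R$ is the measure on $\Omega\times\R^3$ with masses $R^{-3}$ at the points $(\y,R^3v(\y))$ from \eqref{Z}. Along the sequence $R_j=j^{8/\eps}$, the bounds in Lemmas \ref{flat} and \ref{var} are summable. Hence $Z_{R_j}\to\int\chi\,d\mu\int f$ almost everywhere on $\{\omega>0\}$.

Let $\omega$ run through a countable family whose positivity sets cover the cone, and $\chi$ and $f$ through countable dense families. Since the measures are positive, for almost every $(A,\alpha)$ we obtain the vague convergence
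\begin{equation}\label{vague}
\zeta_R(d\y,dz)\to\mu(d\y)\,dz
\end{equation}
along $R_j$. The measure $\zeta_{rR}$ is the image of $r^{-3}\zeta_R$ under $(\y,z)\mapsto(\y/r,rz)$. As $R_{j+1}/R_j\to1$, \eqref{vague} holds as $R\to\infty$ without restriction.

Put $X=c_AR^3$ and consider the quadruples of levels with $X<x_{n_0}\le2X$ and bounded differences. They correspond to points $(\y,z)$ in a fixed compact subset of $\Omega\times\R^3$, with $E=p(y_0)\in(1,2^{2/3}]$. By \eqref{unf},
$$
x_{n_i}-x_{n_0}=\varrho(E)z_i+o(1)
$$
uniformly. Thus for $g\in C_c(\R^3)$,
$$
\frac1X\sum^*_{X<x_{n_0}\le2X}g\big((x_{n_i}-x_{n_0})_{i=1}^3\big)\to
\frac1{c_A}\int_1^{2^{2/3}}\!\!\int_{\R^3}g\big(\varrho(E)z\big)\,\varrho(E)^4\,dz\,dE=\int g .
$$
\end{proof}

The lower orders require no further arithmetic. The next lemma completes the proof of assertion 1.

\begin{lem}\label{lower}
Suppose that $x_n\sim n$ and that $(x_n)$ has Poisson correlations of order $4$. Then it has Poisson correlations of orders $3$ and $2$, and
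\begin{equation}\label{l4}
\sum_{0\le j\le X}\big(\#\{n:\ j\le x_n<j+1\}\big)^4\lesssim X .
\end{equation}
\end{lem}

\begin{proof}
Since $N^4\lesssim1+N(N-1)(N-2)(N-3)$ for integers $N\ge0$, the bound \eqref{l4} follows from \eqref{cor} with $k=4$.

Let $\langle\cdot\rangle$ denote the average over $x\in[0,X]$. For $L\ge1$ put $U(x)=L^{-1}\#\{n:x_n\in[x,x+L]\}$. As $X\to\infty$,
$$
\langle U\rangle\to1,\qquad\big\langle U(U-\tfrac1L)(U-\tfrac2L)(U-\tfrac3L)\big\rangle\to1 .
$$
The second limit is \eqref{cor} for $f(z)=L^{-4}(L-\operatorname{diam}\{0,z_1,z_2,z_3\})_+$. By \eqref{l4} and Minkowski's inequality, $\limsup\langle U^4\rangle$ is bounded uniformly in $L$, and so it equals $1+O(1/L)$. Since $(U-1)^4\le U^4-1-4(U-1)$ for $U\ge0$, we get
\begin{equation}\label{U}
\limsup_{X\to\infty}\big\langle(U-1)^4\big\rangle\lesssim1/L .
\end{equation}

Let $k\in\{2,3\}$ and suppose that the correlations of order $k+1$ are Poisson. For $0\le f\in C_c(\R^{k-1})$, let $Y(x)$ be the sum in \eqref{cor}, taken over $x_{n_0}\in[x,x+1]$. By \eqref{l4}, $\langle Y^{4/3}\rangle$ is bounded, and $\langle Y\rangle$ differs from the normalized sum in \eqref{cor} by $o(1)$.

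Expand $\langle YU\rangle$ as a sum over $k+1$ indices. The terms with a repeated index contribute at most $k\langle Y\rangle/L$. The others give, up to $o(1)$, the correlation sum of order $k+1$ with the test function
$$
f(z)\,\frac1L\int_0^1\mathbf 1_{[0,L]}(z'+r)\,dr,
$$
whose integral is $\int f$. By H\"older's inequality and \eqref{U},
$$
\limsup_{X\to\infty}\Big|\langle Y\rangle-\int f\Big|\lesssim L^{-1/4}.
$$
Letting $L\to\infty$ proves the claim, first for $k=3$ and then for $k=2$.
\end{proof}

\subsection{The perturbed levels}

From now on $(A,\alpha)$ is a fixed pair for which assertion 1 holds, and $\gamma$ is arbitrary. We first rewrite \eqref{sec} in the normalized variables.

\begin{lem}\label{red}
There is a constant $C_0$ such that, for large $X$, every perturbed level $\widetilde x\in[X/2,3X]$ satisfies
\begin{equation}\label{trunc}
\Big|\sum_{x_k<8X}\frac1{x_k-\widetilde x}\Big|\le C_0 .
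\end{equation}
\end{lem}

\begin{proof}
Define $\Lambda$ by $c_A\Lambda^{3/2}=8X$, so that $\widetilde\lambda\le(3/8)^{2/3}\Lambda$. By Weyl's law, the terms of \eqref{sec} with $\lambda_k\ge\Lambda$ contribute
$$
O\Big(\Lambda\sum_{\lambda_k\ge\Lambda}\lambda_k^{-2}\Big)=O(\Lambda^{1/2}).
$$
The sum of $\lambda_k/(\lambda_k^2+1)$ over $\lambda_k<\Lambda$ is also $O(\Lambda^{1/2})$. Hence
$$
\sum_{\lambda_k<\Lambda}\frac1{\lambda_k-\widetilde\lambda}=O(\Lambda^{1/2}).
$$
Multiply this by $2\widetilde\lambda/(3\widetilde x)=O(\Lambda^{-1/2})$ and note that
$$
\frac{2\widetilde\lambda}{3\widetilde x}\,\frac1{\lambda_k-\widetilde\lambda}-\frac1{x_k-\widetilde x}=\frac1{\widetilde x}\,\phi\Big(\frac{x_k}{\widetilde x}\Big),\qquad\phi(r)=\frac{2/3}{r^{2/3}-1}-\frac1{r-1}.
$$
The function $\phi$ is bounded on $[0,16]$, and the sum has $O(X)$ terms.
\end{proof}

Let $s$ be small and put $\rho=s^{3/4}$. In what follows, $X\to\infty$ with $s$ fixed, and $n$ runs over the indices with $X<x_n\le2X$. We divide the poles according to their distance from $x_n$ and define
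\begin{align*}
\nu_n&=\#\{k\ne n:\ |x_k-x_n|\le\rho\},\\
h_n&=\sum_{k:\ \rho<|x_k-x_n|\le1}\frac1{|x_k-x_n|},\\
r_n&=\sup_{|x-x_n|\le1/2}\Big|\sum_{k:\ |x_k-x_n|>1,\ x_k<8X}\frac1{x_k-x}\Big| .
\end{align*}
Call $n$ \emph{regular} if $\nu_n\le2$, $h_n\le3/\rho$ and $r_n\le1/\rho$.

\begin{lem}\label{irr}
For all sufficiently large $X$, the number of irregular indices is $O\big(X\rho^3\log^3(1/\rho)\big)$.
\end{lem}

\begin{proof}
The correlations of order $4$ give
\begin{equation}\label{nu}
\frac1X\sum_n\nu_n(\nu_n-1)(\nu_n-2)\to(2\rho)^3,
\end{equation}
which bounds the number of indices with $\nu_n\ge3$.

Let $h_n^{(3)}$ be the sum of the products of three terms of $h_n$, over all ordered triples of distinct indices. The same correlations give
$$
\frac1X\sum_nh_n^{(3)}\to\big(2\log(1/\rho)\big)^3 .
$$
Every term of $h_n$ is below $1/\rho$. Hence $h_n>3/\rho$ implies
$$
h_n^{(3)}\ge h_n(h_n-1/\rho)(h_n-2/\rho)\ge6\rho^{-3},
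$$
and this happens for $O(X\rho^3\log^3(1/\rho))$ indices.

Finally, let $N_j$ be the number of $x_k<8X$ in $[j,j+1)$, and let $i=\lfloor x_n\rfloor$. If $x_k\in[j,j+1)$ with $|j-i|\ge3$, and $|x-x_n|\le1/2$, then
$$
\frac1{x_k-x}=\frac1{j-i}+O\big((j-i)^{-2}\big).
$$
Each of the other terms of $r_n$ is at most $2$ in modulus. Thus
$$
r_n\lesssim T_i:=\Big|\sum_{j\ne i}\frac{N_j}{j-i}\Big|+\sum_j\frac{N_j}{1+(j-i)^2}.
$$
By the theorem of M.~Riesz \cite{R}, the discrete Hilbert transform, which appears in the first term, is bounded on $\ell^4(\Z)$. The second term is a convolution with a summable sequence. So $\|T\|_4\lesssim\|N\|_4$, and H\"older's inequality and \eqref{l4} give
$$
\#\{n:\ r_n>1/\rho\}\lesssim\rho^3\sum_iN_iT_i^3\lesssim\rho^3\|N\|_4^4\lesssim\rho^3X .
$$
\end{proof}

At a regular index the exact equation can be compared with the model \eqref{model}. As in \cite[Section 3.2]{CKM}, the displacement of a root is at most the error in the equation divided by a lower bound for the derivative. Put
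$$
G_n=\widetilde x_n-\widetilde x_{n-1},\qquad D_n=D(x_n-x_{n-1},\,x_{n+1}-x_n).
$$

\begin{lem}\label{cmp}
Let $s$ be small enough and $X$ large enough. If $n$ is regular and $\min(G_n,D_n)\le s$, then $|G_n-D_n|\le400\,s^2/\rho$.
\end{lem}

\begin{proof}
We may assume that $C_0\le1/\rho$ and $16s\le\rho\le1$. Let
$$
g(x)=\sum_{k:\ |x_k-x_n|\le\rho}\frac1{x_k-x}.
$$
This sum has at most three terms. By \eqref{trunc}, any perturbed level $\widetilde x$ within distance $\rho/2$ of $x_n$ satisfies
\begin{equation}\label{err}
|g(\widetilde x)|\le C_0+2h_n+r_n\le8/\rho\le1/(2s).
\end{equation}

We claim that $x_n-x_{n-1}\le5s$ and $x_{n+1}-x_n\le5s$. This is clear if $D_n\le s$. If $G_n\le s$, the term $k=n$ in $g(\widetilde x_{n-1})$ is at least $1/s$. By \eqref{err}, the negative terms add up to at most $-1/(2s)$. There are at most two of them, so $\widetilde x_{n-1}-x_{n-1}\le4s$, and the first inequality follows. The second follows in the same way from $g(\widetilde x_n)$.

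Consequently the poles of $g$ are exactly $x_{n-1},x_n,x_{n+1}$, and \eqref{err} applies to both $\widetilde x_{n-1}$ and $\widetilde x_n$. By \eqref{model}, $g$ has one zero in each of the two intervals between the poles, and these zeros are $D_n$ apart. On both intervals,
$$
g'(x)\ge(x_n-x)^{-2}\ge1/(25s^2).
$$
Hence each of the two perturbed levels is within $200\,s^2/\rho$ of the corresponding zero.
\end{proof}

It remains to count. For $0<r\le2s$, consider the triples $j<n<k$ with $X<x_n\le2X$ and
$$
D(x_n-x_j,\,x_k-x_n)\le r .
$$
By \eqref{area} and the correlations of order $3$, their number is $X\big(\frac{\pi\sqrt3}4r^2+o(1)\big)$. In each of them, $x_j$ and $x_k$ are within $3s\le\rho$ of $x_n$. If $\nu_n\le2$, this forces $j=n-1$ and $k=n+1$. The triples with $\nu_n\ge3$ number at most $\sum_n\nu_n(\nu_n-1)(\nu_n-2)$. By \eqref{nu}, for large $X$,
$$
\frac1X\#\{n:\ D_n\le r\}=\frac{\pi\sqrt3}4r^2+O(\rho^3).
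$$

Put $s_\pm=s\pm400s^2/\rho$. These numbers lie in $(0,2s]$ for small $s$. By Lemma \ref{cmp}, for regular $n$,
$$
D_n\le s_-\ \Longrightarrow\ G_n\le s\ \Longrightarrow\ D_n\le s_+ .
$$
Together with Lemma \ref{irr}, this shows that for all sufficiently large $X$,
$$
\frac1X\#\{n:\ X<x_n\le2X,\ G_n\le s\}=\frac{\pi\sqrt3}4s^2+O\Big(\frac{s^3}\rho+\rho^3\log^3\frac1\rho\Big).
$$
With $\rho=s^{3/4}$, the error is $O(s^{9/4}\log^3(1/s))$. Summing over dyadic blocks and using $x_N\sim N$ proves assertion 2. \qed

\begin{thebibliography}{99}

\bibitem{ABR} C.~Aistleitner, V.~Blomer and M.~Radziwi\l\l. Triple correlation and long gaps in the spectrum of flat tori. \emph{J. Eur. Math. Soc.} 26 (2024).

\bibitem{AGHH} S.~Albeverio, F.~Gesztesy, R.~H{\o}egh-Krohn and H.~Holden. \emph{Solvable Models in Quantum Mechanics}. Springer, 1988.

\bibitem{AS} S.~Albeverio and P.~\v{S}eba. Wave chaos in quantum systems with point interaction. \emph{J. Stat. Phys.} 64 (1991).

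\bibitem{BBK} G.~Berkolaiko, E.~Bogomolny and J.~P.~Keating. Star graphs and \v{S}eba billiards. \emph{J. Phys. A} 34 (2001).

\bibitem{BT} M.~V.~Berry and M.~Tabor. Level clustering in the regular spectrum. \emph{Proc. R. Soc. Lond. A} 356 (1977).

\bibitem{BGS} E.~Bogomolny, U.~Gerland and C.~Schmit. Singular statistics. \emph{Phys. Rev. E} 63 (2001).

\bibitem{BGiS} E.~Bogomolny, O.~Giraud and C.~Schmit. Nearest-neighbor distribution for singular billiards. \emph{Phys. Rev. E} 65 (2002).

\bibitem{CKM} P.~Chigansky, M.~Kleptsyna and D.~Marushkevych. On the eigenproblem for Gaussian bridges. \emph{Bernoulli} 26 (2020); arXiv:1706.09298.

\bibitem{CdV} Y.~Colin de Verdi\`ere. Pseudo-laplaciens I. \emph{Ann. Inst. Fourier} 32 (1982).

\bibitem{EMM} A.~Eskin, G.~Margulis and S.~Mozes. Quadratic forms of signature $(2,2)$ and eigenvalue spacings on rectangular 2-tori. \emph{Ann. of Math.} 161 (2005).

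\bibitem{KMW} W.~Kim, J.~Marklof and M.~Welsh. Values of ternary quadratic forms at integers and the Berry--Tabor conjecture for 3-tori. Preprint, 2026.

\bibitem{M1} J.~Marklof. Pair correlation densities of inhomogeneous quadratic forms. \emph{Ann. of Math.} 158 (2003).

\bibitem{M2} J.~Marklof. Pair correlation densities of inhomogeneous quadratic forms, II. \emph{Duke Math. J.} 115 (2002).

\bibitem{R} M.~Riesz. Sur les fonctions conjugu\'ees. \emph{Math. Z.} 27 (1928).

\bibitem{RU} Z.~Rudnick and H.~Uebersch\"ar. On the eigenvalue spacing distribution for a point scatterer on the flat torus. \emph{Ann. Henri Poincar\'e} 15 (2014).

\bibitem{Sa} P.~Sarnak. Values at integers of binary quadratic forms. In \emph{Harmonic Analysis and Number Theory}, CMS Conf. Proc. 21, 1997.

\bibitem{Se} P.~\v{S}eba. Wave chaos in singular quantum billiard. \emph{Phys. Rev. Lett.} 64 (1990).

\bibitem{SC} T.~Shigehara and T.~Cheon. Spectral properties of three-dimensional quantum billiards with a pointlike scatterer. \emph{Phys. Rev. E} 55 (1997).

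\bibitem{U} H.~Uebersch\"ar. Quantum chaos for point scatterers on flat tori. \emph{Phil. Trans. R. Soc. A} 372 (2014).

\bibitem{V} J.~M.~VanderKam. Correlations of eigenvalues on multi-dimensional flat tori. \emph{Comm. Math. Phys.} 210 (2000).

\end{thebibliography}

\end{document}
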